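# Quasi-isometric classification of homogeneous manifolds of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two quasi-isometric completely solvable Lie groups are isomorphic whenever one of them admits a left-invariant metric of nonpositive curvature. This classifies homogeneous Hadamard manifolds of every rank up to quasi-isometry. In particular, it proves the conjecture of Hamenstädt and Cornulier that quasi-isometric purely real Heintze groups are isomorphic. The main step turns a height-respecting quasi-isometry into an isomorphism. That step also classifies horospherical products of Heintze groups.

## 1. Introduction

A simply connected Lie group is *completely solvable* if its adjoint representation is triangularizable over $\mathbb R$. Every connected Lie group is quasi-isometric to such a group. Cornulier conjectured that quasi-isometric completely solvable groups are isomorphic [Co2, Conjecture 19.113].

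The negatively curved case goes back to Hamenstädt [Ha]. It concerns the *purely real Heintze groups* $N\rtimes_D\mathbb R$, where $N$ is simply connected nilpotent and the derivation $D$ has positive real eigenvalues [He].

**Previous results.** The conjecture was known within the following classes of Heintze groups:

- Carnot type, by Pansu [P2];
- $N$ abelian, or $N$ Heisenberg with $D$ diagonalizable, by Xie [X1, X2];
- Carnot-by-Carnot type, by Dymarz, Fisher and Xie [DFX].

Carrasco Piaggio showed that being of Carnot type is a quasi-isometry invariant [CP]. With Sequeira he showed the same for the characteristic polynomial of $D$, after rescaling $D$ [CS]. Low dimensions are studied in [KLN].

In higher rank and nonpositive curvature, the classification was known for symmetric spaces [KL, EF] and for particular families; see [Bo, GP].

For the horospherical products $(N_1\times N_2)\rtimes_{(D_1,-D_2)}\mathbb R$, Eskin, Fisher and Whyte treated dimension three [EFW], and Ferragut treated the non-unimodular Carnot case [Fe]. Carnot-by-Carnot factors are treated in [DFX].

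**New results.**

**Theorem A.** *Let $G'$ be a completely solvable Lie group admitting a left-invariant metric of nonpositive sectional curvature. Every completely solvable Lie group quasi-isometric to $G'$ is isomorphic to $G'$.*

Every homogeneous Hadamard manifold $M$ is isometric to a completely solvable group $G_M$ with a left-invariant metric [Al, AW].

**Corollary B.**

1. *Quasi-isometric purely real Heintze groups are isomorphic.*
2. *Homogeneous Hadamard manifolds $M,M'$ are quasi-isometric if and only if $G_M\cong G_{M'}$. In that case they are bi-Lipschitz diffeomorphic.*
3. *Two focal hyperbolic locally compact groups are quasi-isometric if and only if they are commable.*

Part 3 is the "internal" case of the main conjecture of [Co2].

The second theorem has no curvature hypothesis. Let $A=\mathbb R^k$. An *$A$-group* is a simply connected nilpotent Lie group $N$ with a continuous action $a\mapsto\delta_a$ by automorphisms whose weights are real and nonzero. Thus $\mathfrak n=\bigoplus\mathfrak n_\chi$, where $\chi\in A^*\setminus\{0\}$ and $e^{-\chi(a)}\delta_a$ is unipotent on $\mathfrak n_\chi$. Jordan blocks are allowed. The *height* on $N\rtimes A$ is $\pi(xa)=a$.

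**Theorem C.** *Let $N,N'$ be $A$-groups. Suppose there is a quasi-isometry $F:N\rtimes A\to N'\rtimes A$ with $\pi F-\pi$ bounded. Then there is an $A$-equivariant isomorphism $N\to N'$.*

For abelian $N,N'$ and $k=1$, this is due to Farb and Mosher [FM].

**Corollary D.**

1. *Two non-unimodular horospherical products of purely real Heintze groups are quasi-isometric if and only if they are isomorphic.*
2. *The same holds for any two unimodular groups of the form $N\rtimes A$, where $N$ is an $A$-group whose weights span $A^*$.*

*Together, these classify all horospherical products of two purely real Heintze groups.*

Part 1 uses Ferragut's rigidity theorem. Part 2 uses the height theorem of the recent preprint [OA]. Both are stated in §6, and neither is used for Theorems A and C. We do not prove Cornulier's conjecture in full; in particular, we say nothing about its nilpotent case.

**Method.** A boundary map need not have a linear blow-up: consider $(x,y)\mapsto(x+w(y),y)$ with $w$ a Weierstrass function. We therefore linearize in stages. The key observation is that a boundary map which is affine along a subgroup is automatically affine along its normal closure (Proposition 3.5). We can then pass to the quotient and differentiate there in one direction. The remaining error lies in an abelian normal subgroup, and averaging removes it. For Theorem A, an invariant measure on a space of quasi-isometries produces a boundary map to which this argument applies.

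Several ingredients have precedents. Invariant measures on spaces of quasi-isometries come from Shalom [Sh]. They are also used in [OA], as is the recovery of height from boundary volume. Averaging of shears appears in [DX, DFX], and normalizers are used in [CS]. Lemmas 4.5 and 5.2 are versions of the quasi-flat and length–area arguments of Mostow [Mo] and Pansu [P2].

## 2. Standard facts

Lie groups carry left-invariant Riemannian metrics, and $\|g\|=d(1,g)$. In a simply connected nilpotent group, $|n|$ is a Euclidean norm of $\log n$. In $N\rtimes A$ we have $axa^{-1}=\delta_ax$. The symbols $\lesssim$ and $\asymp$ hide uniform multiplicative constants.

**(F1)** In a finite-dimensional representation of $A$ with positive real eigenvalues, a vector with bounded orbit is fixed. So in an $A$-group only $1$ has a bounded orbit. Consequently, distinct cosets $xA\subset N\rtimes A$ are at infinite Hausdorff distance.

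**(F2)** In a simply connected nilpotent group there is $K$, independent of $m$, such that $|n_1\cdots n_m|\le K(s+s^K)$, where $s=\sum|n_i|$. This can be seen in a faithful unipotent representation.

**(F3)** Let $G$ be completely solvable, $\mathfrak c$ a Cartan subalgebra, and $C=\exp\mathfrak c$. There is a generalized weight decomposition $\mathfrak g=\mathfrak c\oplus\bigoplus_{\chi\ne0}\mathfrak g_\chi$. The spaces $\mathfrak g_\chi$ generate the Lie algebra of the *exponential radical* $E\subset[G,G]$. This is a nilpotent normal subgroup, and $G=EC$. By [Gu, Os],
$$1+\|n\|\asymp 1+\log(1+|n|)\qquad(n\in E).$$
The number $\dim G/E$ is the dimension of the asymptotic cones of $G$, and hence is a quasi-isometry invariant [Co1]. If $G=N\rtimes A$ with $N$ an $A$-group, then $E=N=[G,G]$ and we may take $C=A$.

**(F4)** Since $G$ is amenable, every continuous action of $G$ on a compact metrizable space has an ergodic invariant probability measure. The subgroup $C$ is then ergodic too. Indeed, each element of $\exp\mathfrak g_\chi$ is contracted by some element of $C$. By Mautner's lemma it fixes every $C$-invariant vector in $L^2$.

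**(F5)** By Azencott and Wilson [AW], a completely solvable group with a nonpositively curved left-invariant metric has the form $N\rtimes A$, where $N$ is an $A$-group and:

- **(i)** some $a_0\in A$ satisfies $\chi(a_0)>0$ for every weight $\chi$;
- **(ii)** $\ker\chi$ acts trivially on $\mathfrak n_\chi$ for every weight $\chi$.

Here $A$ is a flat, and (ii) can also be seen directly. For $v\in\mathfrak n_\chi$, the function $a\mapsto|\delta_{-a}v|$ is the norm of a Killing field along $A$, so it is convex. It tends to zero in every direction where $\chi>0$. It is therefore nonincreasing in every direction where $\chi\ge0$, and constant along $\ker\chi$. Now apply (F1).

Conditions (i) and (ii) are the only consequences of curvature that we use. They are obvious for Heintze groups.

## 3. Linearization

Let $N,N'$ be $A$-groups. For a map $f:N\to N'$, put
$$f_{x,a}(g)=\delta_{-a}\big(f(x)^{-1}f(x\,\delta_ag)\big),\qquad f_x=f_{x,0}.$$
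Then
$$(f_{x,a})_{y,b}=f_{x\delta_ay,\,a+b},\qquad f_x(gh)=f_x(g)f_{xg}(h).\tag{1}$$
Call a bijection $f$ *controlled* if the maps $f_{x,a}$ and their inverses are uniformly bounded on each bounded set. Since $(f_{x,a})^{-1}=(f^{-1})_{f(x),a}$, the inverse of a controlled map is controlled.

**Theorem 3.1.** *If there is a controlled map $N\to N'$, then there is an $A$-equivariant isomorphism $N\to N'$.*

For $A=\mathbb R$, a bijection that is bi-Lipschitz for homogeneous distances is controlled. So bi-Lipschitz equivalent homogeneous groups with real dilation spectrum are isomorphic, by an isomorphism commuting with the dilations.

Let $f$ be controlled. We first check that the family $\{f_{x,a}\}$ is equicontinuous. Suppose $g_i\to1$ and $f_{x_i,a_i}(g_i)\to y$. For each $b\in A$,
$$\delta_by=\lim f_{x_i,a_i-b}(\delta_bg_i)$$
lies in a compact set independent of $b$. So $y=1$ by (F1). This gives equicontinuity at $1$, and (1) gives it everywhere. The same holds for the inverses.

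Hence the closure $\Omega(f)$ of $\{f_{x,a}\}$ under locally uniform convergence is compact and consists of controlled homeomorphisms. Inversion identifies $\Omega(f)$ with $\Omega(f^{-1})$. By (1), the formula $\omega\cdot xa=\omega_{x,a}$ defines a continuous right action of $N\rtimes A$ on $\Omega(f)$.

An *$A$-subgroup* is a connected $A$-invariant Lie subgroup. We say that $f$ is *affine along* an $A$-subgroup $H$ if there is an equivariant homomorphism $\varphi:H\to N'$ with
$$f(xh)=f(x)\varphi(h)\qquad(x\in N,\ h\in H).$$
In that case $\varphi$ is injective and $f^{-1}$ is affine along $\varphi(H)$. Every element of $\Omega(f)$ is affine along $H$ with the same $\varphi$.

### 3.1. Passing to the normal closure

**Lemma 3.2.** *Let $f$ be controlled and $H$ an $A$-subgroup. If $f_x|_H$ is a homomorphism for every $x$, then $f$ is affine along $H$.*

*Proof.* Put $\varphi_x=f_x|_H$. The homomorphisms $\delta_{-a}\varphi_x\delta_a=f_{x,a}|_H$ form a bounded subset of $\operatorname{Hom}(\mathfrak h,\mathfrak n')$. By (F1) they all equal $\varphi_x$. For $u\in\exp\mathfrak n_\chi$ we therefore have
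$$\varphi_{xu}=f_{xu,a}|_H=(f_{x,a}\cdot\delta_{-a}u)|_H .$$
Let $a\to\infty$ along a ray on which $\chi>0$, so that $\delta_{-a}u\to1$. Uniform continuity of the action on the compact space $\Omega(f)$ gives $\varphi_{xu}=\varphi_x$. Such elements $u$ generate $N$. ∎

**Lemma 3.3.** *Let $f$ be controlled and affine along $H$, and let $g$ normalize $H$. Then for all $x\in N$ and $h\in H$,*
$$f_{xh}(g)=f_x(g),\qquad f_x(g)^{-1}\varphi(h)f_x(g)=\varphi(g^{-1}hg).$$

*Proof.* We have $f_{xh}(g)=\varphi(h)^{-1}f_x(g)\varphi(g^{-1}hg)$. The left side is bounded in $h$. The right side is polynomial in $h$, in exponential coordinates. So both are constant. ∎

The next lemma is a uniform version of the Mautner phenomenon for nilpotent groups.

**Lemma 3.4.** *Let $\Phi:N\to\mathbb R^d$ be bounded, and put $\ell(g)=\sup_x|\Phi(xg)-\Phi(x)|$. Suppose $\ell(g)\to0$ as $g\to1$. Then the Lie algebra $\mathfrak p$ of the closed subgroup $\{\ell=0\}$ is an ideal.*

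*Proof.* The function $\ell$ is symmetric and subadditive, hence continuous. Let $\mathfrak m$ be the normalizer of $\mathfrak p$, and suppose $\mathfrak m\ne\mathfrak n$. By nilpotence there is $Y\notin\mathfrak m$ with $[Y,\mathfrak m]\subset\mathfrak m$. Choose $X\in\mathfrak p$ with $[Y,X]\notin\mathfrak p$. For fixed $t$, put
$$g_\varepsilon=\exp(\varepsilon Y)\exp(tX/\varepsilon)\exp(-\varepsilon Y)=\exp\big(\tfrac t\varepsilon e^{\varepsilon\operatorname{ad}Y}X\big)\in\exp\mathfrak m .$$
Then $\ell(g_\varepsilon)\le2\ell(\exp\varepsilon Y)\to0$.

The function $\ell$ descends to a continuous function on the group $\exp\mathfrak m/\exp\mathfrak p$. In that group $g_\varepsilon$ converges to the class of $\exp t[Y,X]$. So $\ell(\exp t[Y,X])=0$ for all $t$, contradicting $[Y,X]\notin\mathfrak p$. ∎

**Proposition 3.5.** *A controlled map that is affine along $H$ is affine along the normal closure $I$ of $H$.*

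*Proof.* Enlarge $H$ to have maximal dimension among the $A$-subgroups of $I$ that contain it and along which $f$ is affine. Suppose $H\neq I$. Then the normalizer $H^+$ of $H$ in $I$ is an $A$-subgroup of larger dimension.

Fix $g\in H^+$. By Lemma 3.3, the function $\Phi(x)=\log f_x(g)$ is right $H$-invariant. It satisfies the hypotheses of Lemma 3.4, by compactness of $\Omega(f)$. It is therefore right $I$-invariant. For $g,g'\in H^+$ this gives
$$f_x(g'g)=f_x(g')f_{xg'}(g)=f_x(g')f_x(g).$$
By Lemma 3.2, $f$ is affine along $H^+$, a contradiction. ∎

### 3.2. Differentiating in one direction

**Proposition 3.6.** *If $f$ is controlled and $N\ne1$, then some element of $\Omega(f)$ is affine along a one-dimensional $A$-subgroup.*

*Proof.* Among the weights of $N$ and $N'$, choose $\chi$ such that no $\lambda\chi$ with $0<\lambda<1$ is a weight of either group. Replacing $f$ by $f^{-1}$ if necessary, assume $\chi$ is a weight of $N$. Choose $X\ne0$ with $\delta_aX=e^{\chi(a)}X$ for all $a$.

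For $\omega\in\Omega(f)$ put $v_\omega(t)=\log\omega(\exp tX)$. Then
$$v_\omega(e^{\chi(a)}t)=\delta_av_{\omega a}(t).\tag{2}$$
Take the weight spaces of $\mathfrak n'$ to be orthogonal. Let $B$ be a closed ball about $0$ containing all $v_\omega(t)$ with $|t|\le1$. By (2),
$$v_\omega(t)\in\delta_aB\quad\text{whenever }|t|\le e^{\chi(a)}.\tag{3}$$

*Step 1: $|v_\omega(t)|\lesssim|t|$ for $|t|\le 1$.* If a weight $\psi$ is not a positive multiple of $\chi$, choose $a$ with $\chi(a)>0>\psi(a)$. Applying (3) to large multiples of $a$ shows that the $\psi$-component of $v_\omega(t)$ vanishes. So $v_\omega(t)$ lies in the subalgebra $\mathfrak u'=\bigoplus_{\lambda\ge1}\mathfrak n'_{\lambda\chi}$.

Fix $b$ with $\chi(b)=1$. Taking $a=(\log|t|)b$ in (3) shows that the components with $\lambda>1$ are uniformly $o(|t|)$.

Let $w_\omega(t)$ be the $\chi$-component. Taking this component is a homomorphism on $\exp\mathfrak u'$, so
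$$w_\omega(s+t)=w_\omega(s)+w_{\omega\cdot\exp sX}(t).$$
On $\mathfrak n'_\chi$ write $\delta_{sb}=e^se^{sT}$ with $T$ nilpotent. For $t\ne0$, divide $[0,t]$ into $m$ equal parts. By (3) and convexity of $B$,
$$e^{\log(m/|t|)T}\,w_\omega(t)\in|t|B\qquad(m\ge1).$$
Thus the polynomial $s\mapsto e^{sT}w_\omega(t)$ is bounded along a sequence tending to infinity. It is therefore constant, and $w_\omega(t)\in|t|B$. This completes Step 1.

*Step 2: the derivative is constant.* By Step 1, the curves $t\mapsto\omega(\exp tX)$ are uniformly Lipschitz in the Riemannian manifold $N'$. Put $p(\omega)=v_\omega'(0)$ where this exists. This is a bounded Borel function. For almost every $t$, the left logarithmic derivative of the curve at $t$ is $p(\omega\cdot\exp tX)$.

By (2), $p(\omega a)=e^{\chi(a)}\delta_{-a}p(\omega)$. Since $p$ is bounded, (F1) gives $p(\omega a)=p(\omega)$.

Take an ergodic invariant probability measure $\mu$ on $\Omega(f)$. By Fubini, $p$ is defined almost everywhere. By (F4) it is almost everywhere equal to a constant $X'$. By Fubini again, almost every $\omega$ satisfies $\omega(\exp tX)=\exp tX'$ for all $t$. This is a closed condition, so it holds on the invariant set $\operatorname{supp}\mu$. By Lemma 3.2, every element of that set is affine along $\exp\mathbb RX$. ∎

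### 3.3. Averaging

**Proposition 3.7.** *Suppose a controlled map $f$ is affine along a normal $A$-subgroup $H\ne N$. Then some controlled map $N\to N'$ is affine along a strictly larger $A$-subgroup.*

*Proof.* By Lemma 3.3 and surjectivity, $H'=\varphi(H)$ is normal in $N'$. The map $f$ induces a controlled map $\bar f:N/H\to N'/H'$. The induced map $\Omega(f)\to\Omega(\bar f)$ is continuous with dense image, so it is onto.

By Propositions 3.6 and 3.5, we may replace $f$ by an element of $\Omega(f)$ and assume that $\bar f$ is affine along $J/H$, where $J\supsetneq H$ is a normal $A$-subgroup. In particular $f(1)=1$.

Fix $x,g\in N$ and consider the bounded family
$$f_{jx}(g),\qquad j\in J.$$
Since $Jx=xJ$, Lemma 3.3 applied to $\bar f$ shows that these elements agree modulo $H'$. Lemma 3.3 applied to $f$ shows that they all act on $H'$ by the same conjugation. They therefore lie in a single coset of the centre $Z$ of $H'$. This centre is a vector group, normal in $N'$ and $A$-invariant.

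The abstract group $J$ is nilpotent, so $\ell^\infty(J)$ has a right-invariant mean. It defines an average of bounded $Z$-valued families. For a bounded family $y_j=yz_j$ in a coset $yZ$, put
$$\operatorname{Av}_j y_j=y\operatorname{Av}_j z_j .$$
This does not depend on the choice of $y$. It commutes with every $\delta_a$, and it is bounded in terms of a bound for the family. Conjugation acts linearly on $Z$, so for two such families
$$\operatorname{Av}_j(y_jy'_j)=(\operatorname{Av}_jy_j)(\operatorname{Av}_jy'_j).$$

Define $F(x)=\operatorname{Av}_jf_j(x)$. Since $f_j(xg)=f_j(x)f_{jx}(g)$, we obtain
$$F_{x,a}(g)=\operatorname{Av}_jf_{jx,a}(g).\tag{4}$$
Thus the maps $F_{x,a}$ are uniformly bounded on bounded sets. Also $F(xh)=F(x)\varphi(h)$ for $h\in H$, and $F$ induces $\bar f$. Hence $F$ is bijective.

Suppose a sequence $F_{x_i,a_i}(g_i)$ is bounded. Since $\bar f$ is controlled, $g_i=g_i'h_i$ with $g_i'$ bounded and $h_i\in H$. The identity $F_{x_i,a_i}(g_i)=F_{x_i,a_i}(g_i')\varphi(h_i)$ shows that $\varphi(h_i)$ is bounded, and hence so is $h_i$. Therefore $F$ is controlled.

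Finally, (4) and invariance of the mean give $F_{jx}=F_x$ for $j\in J$. Since $J$ is normal, also $F_{xj}=F_x$. By (1), every $F_x|_J$ is a homomorphism. By Lemma 3.2, $F$ is affine along $J$. ∎

*Proof of Theorem 3.1.* Choose a controlled map that is affine along an $A$-subgroup $H$ of the largest possible dimension. By Proposition 3.5, $H$ is normal. By Proposition 3.7, $H=N$. Then $\varphi$ is the required isomorphism. ∎

### 3.4. Proof of Theorem C

We use the shadowing property of an automorphism $T$ of $N'$ with no eigenvalue of modulus one. It says that if $(Ty_m)^{-1}y_{m+1}$ is bounded for $m\in\mathbb Z$, then there is $y$ such that $(T^my)^{-1}y_m$ is bounded. The second bound depends only on $T$ and the first bound.

For a vector group, this follows by summing geometric series. In general, induction applied modulo the centre gives $y_m=T^m(y)z_mk_m$, with $z_m$ central and $k_m$ bounded. Then $(Tz_m)^{-1}z_{m+1}$ is bounded, and the vector case finishes the argument.

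After a bounded modification, write $F(xa)=y(x,a)\,a$ with $y(x,a)\in N'$. Choose $b\in A$ on which no weight of $N'$ vanishes. Apply shadowing to $T=\delta_{-b}$ and $y_m=\delta_{-a-mb}\,y(x,a+mb)$. It gives an element $f(x)\in N'$ such that
$$d\big(F(x\cdot(a+mb)),\ f(x)\cdot(a+mb)\big)$$
is bounded uniformly in $x$, $a$ and $m$.

The element $f(x)$ does not depend on $a$. Indeed, parallel lines in $xA$ stay at bounded distance, and only $1$ has a bounded $T$-orbit. So $F$ is at bounded distance from the map $xa\mapsto f(x)a$.

The same construction for a coarse inverse of $F$ gives an inverse of $f$, by (F1). Finally,
$$\|g\|=d\big(xa,\ x\delta_a(g)a\big),\qquad\|f_{x,a}(g)\|=d\big(f(x)a,\ f(x\delta_ag)a\big),$$
with lengths measured in the semidirect products. Hence $f$ is controlled, and Theorem 3.1 applies. ∎

## 4. From a quasi-isometry to a boundary map

### 4.1. Drift

Let $F:G\to G'$ be a quasi-isometry between completely solvable groups. In this subsection, $\pi$ denotes the projection of either group to its abelianization.

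**Lemma 4.1.** *Let $(g_m)$ be a sequence with bounded steps in a completely solvable group $G$. If $\pi(g_m)=o(m)$, then $\|g_m\|=o(m)$.*

*Proof.* The image of $g_m$ in the nilpotent group $G/E$ has length $o(m)$. Otherwise, rescaling gives a nonconstant Lipschitz curve in the asymptotic cone of $G/E$, which is a Carnot group [P1]. This curve has constant projection to the abelianization. That is impossible, because a horizontal curve is determined by its starting point and this projection.

So $g_j=n_jh_j$ with $n_j\in E$ and $\max_{j\le m}\|h_j\|=o(m)$. For $j<m$, the elements $n_j^{-1}n_{j+1}=h_jg_j^{-1}g_{j+1}h_{j+1}^{-1}$ have length $o(m)$. By (F3) their Euclidean norms are at most $e^{o(m)}$. By (F2), $|n_m|\le e^{o(m)}$. Thus $\|n_m\|=o(m)$. ∎

We may assume that $F$ is Lipschitz. To arrange this, extend it from the vertices of a bounded-geometry triangulation, one skeleton at a time. The extensions have uniform Lipschitz constants because $G'$ is homogeneous and diffeomorphic to Euclidean space.

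The closure of the family of maps $x\mapsto F(g)^{-1}F(gx)$ is a compact space of uniformly Lipschitz, uniform quasi-isometries. The group $G$ acts on it on the right by
$$(\omega g)(x)=\omega(g)^{-1}\omega(gx).$$
Fix an ergodic invariant probability measure $\mu$, and let $\Omega$ be its support.

The function $\tau(\omega,g)=\pi(\omega(g))$ is a cocycle: $\tau(\omega,gh)=\tau(\omega,g)+\tau(\omega g,h)$. Hence
$$\int\tau(\omega,g)\,d\mu=L\pi(g)$$
for a linear map $L$ between the abelianizations. Let $C\subset G$ be as in (F3).

**Lemma 4.2.** *Let $\sigma$ be a real Borel cocycle for the action of $C$ on an invariant conull subset of $\Omega$, with $|\sigma(\omega,c)|\lesssim\|c\|$. Put $\ell(c)=\int\sigma(\omega,c)\,d\mu$. For each $c$, almost everywhere $\sigma(\omega,c^m)/m\to\ell(c)$. If $C$ is abelian, then almost every $\omega$ satisfies $\sigma(\omega,c)=\ell(c)+o(|c|)$ as $c\to\infty$.*

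*Proof.* The limit exists by Birkhoff's theorem. For $h\in C$,
$$|\sigma(\omega h,c^m)-\sigma(\omega,c^m)|\lesssim\|h\|+\|c^{-m}hc^m\|=o(m).$$
The last estimate holds because $C$ is nilpotent and the component of $\log(c^{-m}hc^m)$ in the $j$-th layer of its lower central series is $O(m^{j-1})$. So the limit is $C$-invariant, and it is constant by (F4).

For the last assertion, use a countable dense set of directions and the fact that $\sigma(\omega,\cdot)$ is uniformly Lipschitz. ∎

**Lemma 4.3.** *The map $L$ is an isomorphism.*

*Proof.* The group $C$ surjects onto $G/[G,G]$. Suppose $c\in C$ and $L\pi(c)=0$. Lemmas 4.2 and 4.1 give $\|\omega(c^m)\|=o(m)$ almost everywhere. Thus $\|c^m\|=o(m)$, and $\pi(c)=0$. So $L$ is injective. The same argument for a quasi-isometry $G'\to G$ shows that the two abelianizations have equal dimension. ∎

From now until the end of §5, **$G'=N'\rtimes A$ satisfies (F5)**, and $a_0$ is as in (F5)(i). Write
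$$\omega(g)=n(\omega,g)\,\tau(\omega,g),\qquad n(\omega,g)\in N'.$$
Then
$$n(\omega,gh)=n(\omega,g)\,\delta_{\tau(\omega,g)}n(\omega g,h).\tag{5}$$

**Proposition 4.4.** *The map $L\pi$ identifies $C$ with $A$. Under this identification $G=N\rtimes A$, where $N$ is an $A$-group whose weights are all positive on $a_0$.*

*Proof.* Take $c\in C$ such that every weight of $N'$ is positive on $b=L\pi(c)$. These elements form a nonempty open subset of $C$. Put $\tau_m=\tau(\omega,c^m)$, so that almost everywhere $\tau_m=mb+o(m)$. By (5),
$$\delta_{-\tau_m}n(\omega,c^m)=\prod_{j=0}^{m-1}\delta_{\tau_j-\tau_m}n(\omega c^j,c).$$
The factors have norm at most $e^{o(m)}$, uniformly in $j$. By (F2) and (F3), $d(\omega(c^m),mb)=o(m)$.

Fix $u\in G$ and apply this to both $\omega$ and $\omega u$. The points $\omega(u)\cdot(mb)$ and $mb$ stay at bounded distance. Hence $d(\omega(uc^m),\omega(c^m))=o(m)$, and so $\|c^{-m}uc^m\|=o(m)$.

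Taking $u\in\exp\mathfrak g_\chi\setminus\{1\}$ and using (F3), we get $\chi(\log c)\ge0$. This holds on an open set of elements $c$, so the inequality is strict for every nonzero weight $\chi$.

No sum of nonzero weights can therefore vanish. So the Lie algebra of $N:=E$ is $\bigoplus_{\chi\ne0}\mathfrak g_\chi$, and $G=N\rtimes C$. By (F3), $\dim C=\dim A$. The surjective homomorphism $L\pi:C\to A$ is thus an isomorphism. ∎

If $N'=1$, this proof shows that $N=1$, and Theorem A holds. Assume from now on that $N'\ne1$. By Lemma 4.2, on an $A$-invariant conull set,
$$\tau(\omega,a)=a+o(|a|).\tag{6}$$

### 4.2. Flats

**Lemma 4.5.** *Let $q:A\to G'$ be a Lipschitz quasi-isometric embedding with $d(q(a),a)=o(|a|)$. The Hausdorff distance between $q(A)$ and $A$ is bounded in terms of $G'$ and the Lipschitz and quasi-isometry constants of $q$.*

*Proof.* Let $k=\dim A$. We construct a retraction onto $A$ whose $k$-dimensional Jacobian decays exponentially away from $A$.

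Choose a Euclidean norm on $\mathfrak n'$ with $\langle[a_0,v],v\rangle>0$ for $v\neq0$. Define a smooth function $s$ on $N'\setminus\{1\}$ by $|\delta_{-s(n)a_0}n|=1$. Let $\theta$ be smooth and nondecreasing, with $\theta(t)=0$ for $t\le0$ and $\theta(t)=t$ for $t\ge1$. Put $\rho=\theta\circ s$ and $\rho(1)=0$. Writing elements of $G'$ in the order $an$, define
$$r(an)=a+\rho(n)a_0 .$$

We estimate $dr$ in a left-invariant frame where $s\ge0$. Write $n=\delta_{sa_0}n_0$ with $|n_0|=1$.

- The derivative of $s$ at $n$ along $Y\in\mathfrak n'$ equals its derivative at $n_0$ along $\delta_{-sa_0}Y$. It is thus $O(e^{-\kappa s}|Y|)$ for some $\kappa>0$.
- For $b\in A$ we have $an\cdot(tb)=(a+tb)\,\delta_{-tb}n$. The derivative of $s(\delta_{-tb}n)$ equals that of $s(\delta_{-tb}n_0)$. It is $O(|b|)$, and it equals $-1$ for $b=a_0$.

So $r$ is a smooth Lipschitz retraction onto $A$. Where $s\ge1$, the map $dr$ kills $a_0$ and is $O(e^{-\kappa s})$ on $\mathfrak n'$. It is therefore within $O(e^{-\kappa s})$ of a map of rank less than $k$. Also $d(an,r(an))\lesssim1+\rho(n)$. After decreasing $\kappa$, we obtain
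$$\|\Lambda^kdr_x\|\lesssim e^{-\kappa\,d(x,r(x))}\qquad(x\in G').$$

Since $rq(a)=a+o(|a|)$, the map $rq:A\to A$ has degree one and is onto. Fix $p\in A$. The area formula, applied to the preimage of the unit ball about $p$, gives
$$1\lesssim\int_Ae^{-\kappa\,d(q(a),p)}\,da .$$
The set $\{a:d(q(a),p)\le t\}$ has volume $\lesssim(1+t)^k$. So the integral is $\lesssim e^{-\kappa\, d(p,q(A))/2}$. Hence $d(p,q(A))$ is uniformly bounded.

For each $p$ choose $a(p)$ with $q(a(p))$ uniformly close to $p$. Then $p\mapsto a(p)$ is a quasi-isometric embedding $\mathbb R^k\to\mathbb R^k$. Such a map is coarsely onto, with a constant depending only on $k$ and its quasi-isometry constants. So $q(A)$ also lies uniformly close to $A$. ∎

**Proposition 4.6.** *There are homeomorphisms $f_\omega:N\to N'$, for $\omega\in\Omega$, such that $f_\omega(1)=1$, both $f_\omega$ and $f_\omega^{-1}$ depend continuously on $\omega$, and*
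$$f_\omega(x\,\delta_ag)=f_\omega(x)\,\delta_{\tau(\omega,xa)}f_{\omega xa}(g)\qquad(x,g\in N,\ a\in A).\tag{7}$$
*Moreover, the maps $\tau(\omega,\cdot):A\to A$ are uniform quasi-isometries.*

*Proof.* By (5) and (6), the limit $\beta(\omega)=\lim_m n(\omega,-ma_0)$ exists almost everywhere, since the increments decay exponentially. Expand $n(\omega,a-ma_0)$ by (5) in both orders and let $m\to\infty$. This gives
$$\omega(a)\beta(\omega a)=\beta(\omega)\tau(\omega,a).\tag{8}$$

By (8), the cocycle $\|\beta(\omega a)\|-\|\beta(\omega)\|$ is $O(|a|)$. By Lemma 4.2 it equals $\ell(a)+o(|a|)$ for a linear form $\ell$. It is bounded below as a function of $a$, so $\ell=0$. Thus, for almost every $\omega$, the map
$$q(a)=\beta(\omega)^{-1}\omega(a)=\tau(\omega,a)\beta(\omega a)^{-1}$$
satisfies the hypotheses of Lemma 4.5. So $\omega(A)$ is within a uniform Hausdorff distance $R$ of $\beta(\omega)A$.

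Consider the set of pairs $(\omega,y)\in\Omega\times N'$ such that $\omega(A)$ and $yA$ are within Hausdorff distance $R$. This set is closed. It is compact, because $1\in\omega(A)$ bounds $y$. Its projection to $\Omega$ has dense image and is injective by (F1). It is therefore the graph of a continuous extension of $\beta$ to all of $\Omega$. By continuity, (8) holds everywhere.

Now put
$$c(\omega,g)=\beta(\omega)^{-1}\omega(g)\beta(\omega g).$$
This is a continuous cocycle with height $\tau$. The maps $c(\omega,\cdot)$ are uniform quasi-isometries. On $A$ we have $c(\omega,a)=\tau(\omega,a)$, with uniformly coarsely dense image in $A$. This proves the last assertion. It also shows that there is a continuous map $f_\omega$ with
$$c(\omega,xa)=f_\omega(x)\,\tau(\omega,xa).$$
The cocycle identity, applied to $xag=x\delta_a(g)a$, is exactly (7).

The image of $xA$ under $c(\omega,\cdot)$ is uniformly coarsely dense in $f_\omega(x)A$. By (F1), $f_\omega$ is injective. If $f_\omega(x)$ is bounded, then $xA$ passes uniformly near $1$, so $x$ is bounded. Thus the maps $f_\omega$ are uniformly proper.

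Given $y\in N'$, each point $y\cdot(-ma_0)$ is uniformly close to the image of $c(\omega,\cdot)$. So there are $x_m$ such that $\delta_{ma_0}(y^{-1}f_\omega(x_m))$ is bounded. Then $f_\omega(x_m)\to y$, and properness shows that $f_\omega$ is onto.

Hence $(\omega,x)\mapsto(\omega,f_\omega(x))$ is a proper continuous bijection $\Omega\times N\to\Omega\times N'$. It is therefore a homeomorphism. ∎

## 5. Bounding the height error

To apply Theorem 3.1, we want to replace $\tau(\omega,xa)$ by $a$ in (7). We do so one ray of weights at a time. The only exceptions will come from direct factors isomorphic to the affine group of the line.

For an open ray $\xi\subset A^*$, let $U_\xi=\exp\bigoplus_{\chi\in\xi}\mathfrak n_\chi$. Define $U'_\xi\subset N'$ in the same way. If $U'_\xi\ne1$, let $\psi_\xi$ be the smallest weight of $N'$ on $\xi$, and put $\sigma_\xi=\psi_\xi\circ\tau$. By (F5)(ii), the action of $a$ on $U'_\xi$ depends only on $\psi_\xi(a)$.

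**Lemma 5.1.**

1. *For all $\omega$ and $\xi$, $f_\omega(U_\xi)=U'_\xi$. In particular, $N$ and $N'$ have the same rays of weights.*
2. *For each such ray $\xi$, the subgroup $\ker\xi$ acts trivially on $U_\xi$.*
3. *The cocycle $\sigma_\xi$ is bounded on $\Omega\times U_\eta$ for every other ray $\eta$.*

*Proof.* (1) Let $u\in U_\xi$, and let $\psi\notin\xi$ be a weight of $N'$. Choose $a$ on which $\xi$ is positive and $\psi$ is negative. By (7),
$$f_\omega(u)=\delta_{\tau(\omega,ma)}f_{\omega\cdot ma}(\delta_{-ma}u).$$
Letting $m\to\infty$ and using (6), we see that the $\psi$-component of $\log f_\omega(u)$ vanishes for almost every $\omega$. By continuity it vanishes for every $\omega$. So $f_\omega(U_\xi)\subset U'_\xi$.

Invariance of domain gives $\dim U_\xi\le\dim U'_\xi$. Since $\dim N=\dim N'$, equality holds for every $\xi$. Thus $f_\omega(U_\xi)$ is both open and closed in $U'_\xi$.

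(2) The group $\ker\xi$ acts unipotently on $U_\xi$, so it fixes some $u_0\neq1$. For $a\in\ker\xi$, equation (7) gives $f_\omega(u_0)=\delta_{\tau(\omega,a)}f_{\omega a}(u_0)$. The points $f_\omega(u_0)$ lie in a compact subset of $U'_\xi\setminus\{1\}$. Hence $\sigma_\xi$ is bounded on $\Omega\times\ker\xi$.

By (7) and properness, every orbit of $\ker\xi$ in $U_\xi$ is then bounded. By (F1) it is a point.

(3) Both rays are positive on $a_0$, so they are linearly independent. Every element of $U_\eta$ can therefore be conjugated into the unit ball by an element of $\ker\xi$. The cocycle $\sigma_\xi$ is bounded on that ball and on $\ker\xi$. ∎

### 5.1. A length–area lemma

Let $U$ be a simply connected nilpotent group with dilations $e^{tD}$, where $D$ has real eigenvalues and smallest eigenvalue $1$. Let $B$ be the closed unit ball of a Euclidean norm satisfying $\langle Dv,v\rangle>0$ for $v\ne0$. Put
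$$B_r=e^{(\log r)D}B,\qquad Q=\operatorname{tr}D .$$
The sets $xB_r$ are the balls of a quasi-metric, and their Haar volume is $r^Q\operatorname{vol}B$. In particular, the Lebesgue differentiation theorem holds for them. Let $U',D',B'_r,Q'$ be a second set of such data.

Call a homeomorphism $f:U\to U'$ *quasisymmetric* if there is $K$ such that, for all $x$ and $r$, some $s$ satisfies
$$f(x)B'_{s/K}\subset f(xB_r)\subset f(x)B'_{Ks},$$
and the same condition holds for $f^{-1}$.

**Lemma 5.2.** *If $\dim U\ge2$ and $f$ is quasisymmetric, then $Q=Q'$, and the measure $\nu(S)=\operatorname{vol}f(S)$ is not singular with respect to Haar measure.*

*Proof.* Put $\rho_r(x)=\nu(xB_r)^{1/Q'}/r$. After enlarging $K$,
$$f(xB_r)\subset f(x)B'_{Kr\rho_r(x)}.\tag{9}$$
For compact $S$ and $r\le1$, Fubini gives
$$\int_S\rho_r^{Q'}\le r^{Q-Q'}\operatorname{vol}(B)\,\nu(SB).\tag{10}$$

We claim that $\rho_r$ does not tend to zero in $L^1_{\rm loc}$ as $r\to0$. Suppose it does. Choose a unit vector $X$ with $DX=X$. By Fubini, there are a point $x$ and a sequence $r_i\to0$ with
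$$\int_0^1\rho_{r_i}(x\exp tX)\,dt\to0.$$

Let $\gamma(t)=f(x)^{-1}f(x\exp tX)$ for $0\le t\le1$. Let $M\ne1$ be the smallest connected dilation-invariant Lie subgroup containing $\gamma$. Choose a nonzero homomorphism $p:M\to\mathbb R$ with $p\circ e^{tD'}=e^{\lambda t}p$. Then $\lambda\ge1$. By minimality of $M$, the function $p\gamma$ is not identically zero.

On $M\cap B'_s$ we have $|p|\lesssim s^\lambda$. The quantity $r\rho_r$ is locally bounded, uniformly for $r\le1$. So (9) gives
$$|p\gamma(t+r)-p\gamma(t)|\lesssim r\rho_r(x\exp tX).$$
For every $T<1$, it follows that
$$p\gamma(T)=\lim_i\int_0^T\frac{p\gamma(t+r_i)-p\gamma(t)}{r_i}\,dt=0.$$
This contradiction proves the claim.

The claim and (10) give $Q\le Q'$. By symmetry, $Q=Q'$. Since $Q\ge\dim U>1$, estimate (10) now shows that the functions $\rho_r$ are locally uniformly integrable. If $\nu$ were singular, they would tend to zero almost everywhere, and hence in $L^1_{\rm loc}$. This contradicts the claim. ∎

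### 5.2. The height bound

Call a ray of weights $\xi$ *exceptional* if $\dim U_\xi=1$ and $\xi$ does not lie in the linear span of the other rays of weights.

**Proposition 5.3.** *If $\xi$ is not exceptional, then $\psi_\xi(\tau(\omega,g)-\pi(g))$ is bounded on $\Omega\times G$.*

*Proof.* We drop the index $\xi$. Let $\chi$ be the smallest weight of $N$ on $\xi$. It suffices to prove
$$\sigma(\omega,a)=\chi(a)+O(1)\quad\text{on }\Omega\times A.\tag{11}$$
Indeed, integrating (11) gives $\chi=\psi$. The cocycle in the statement is then bounded on $A$. It is also bounded on the unit ball $W$ of $G$, and $G=AWA$.

*Case 1: $\dim U=1$.* Here $\sigma$ is a linear combination of the cocycles $\sigma_\eta$ with $\eta\ne\xi$. By Lemma 5.1(3), it is bounded on $\Omega\times U$.

Identify $U$ and $U'$ with the additive group $\mathbb R$. By compactness, $|f_\omega(1)|\asymp1$. By (7),
$$|f_\omega(x+1)-f_\omega(x)|=e^{\sigma(\omega,x)}|f_{\omega x}(1)|\asymp1 .$$
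Since $f_\omega$ is monotone, $|f_\omega(t)|\asymp t$ for $t\ge1$. On the other hand, (7) gives
$$f_\omega(e^{\chi(a)})=e^{\sigma(\omega,a)}f_{\omega a}(1).$$
This proves (11) when $\chi(a)\ge0$. The cocycle identity gives it for all $a$.

*Case 2: $\dim U\ge2$.* By Lemma 5.1(2) and (F5)(ii), we can write $\delta_a=e^{\chi(a)D}$ on $U$ and $\delta_a=e^{\psi(a)D'}$ on $U'$. Both derivations have smallest eigenvalue $1$.

Each $f_\omega|_U$ is quasisymmetric. To see this, note that these maps and their inverses form compact families of homeomorphisms fixing the identity. For a ball $xB_r$, apply (7) with $\chi(a)=\log r$. For a ball $f_\omega(x)B'_s$, apply (7) with $\sigma(\omega,xa)=\log s+O(1)$. Such an $a$ exists by the last assertion of Proposition 4.6.

Put $\nu_\omega(S)=\operatorname{vol}f_\omega(S)$ for $S\subset U$. By Lemma 5.2, $Q=Q'$ and no $\nu_\omega$ is singular. By (7),
$$\nu_{\omega xa}(S)=e^{-Q\sigma(\omega,xa)}\,\nu_\omega(x\,\delta_aS)\qquad(x\in U).\tag{12}$$
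Let $\hat\nu_\omega$ be the multiple of $\nu_\omega$ giving integral $1$ to a fixed nonzero, nonnegative function in $C_c(U)$. Both $\nu_\omega$ and $\hat\nu_\omega$ depend continuously on $\omega$ in the vague topology.

Let $Y$ be the Borel set of $\omega$ for which $\hat\nu_{\omega\cdot(-ma_0)}$ converges to a Haar measure as $m\to\infty$. By (12) and Lebesgue differentiation, $\omega x\in Y$ for almost every $x$ at which the absolutely continuous part of $\nu_\omega$ has positive density. For each $\omega$, these points $x$ have positive Haar measure. By Fubini and invariance of $\mu$, we get $\mu(Y)>0$.

By Poincaré recurrence, almost every $\omega$ is a limit point of the sequence $\omega\cdot(-ma_0)$. So for almost every $\omega\in Y$, the measure $\nu_\omega$ is itself a Haar measure. The set of $\omega$ with this property is closed, is $A$-invariant by (12), and has positive measure. By (F4) it is all of $\Omega$.

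Thus $\nu_\omega=j(\omega)\operatorname{vol}$, where $j$ is continuous and positive on the compact space $\Omega$. Equation (12) becomes
$$j(\omega a)=e^{Q(\chi(a)-\sigma(\omega,a))}j(\omega),$$
which proves (11). ∎

### 5.3. Proof of Theorem A

Let $\xi_1,\dots,\xi_d$ be the exceptional rays. Choose $a_i\in A$ on which $\xi_i$ is positive and every other ray of weights vanishes. Then
$$A=A_1\oplus\bigoplus_i\mathbb Ra_i,\qquad A_1=\bigcap_i\ker\xi_i .$$

By Lemma 5.1(2), $a_i$ acts trivially on every $U_\eta$ with $\eta\neq\xi_i$. So the derivation $\operatorname{ad}a_i$ of $\mathfrak n$ is diagonalizable, and the Lie algebra of $U_{\xi_i}$ is its only eigenspace with nonzero eigenvalue. This line is therefore an ideal, and it is central because $\mathfrak n$ is nilpotent.

Let $N_1$ be the subgroup of $N$ fixed by all the $a_i$. It is generated by the non-exceptional groups $U_\xi$. Define $N_1'$ in the same way. The same reasoning applies to $G'$, and we obtain
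$$G\cong(N_1\rtimes A_1)\times\operatorname{Aff}^d,\qquad G'\cong(N_1'\rtimes A_1)\times\operatorname{Aff}^d,\tag{13}$$
where $\operatorname{Aff}$ is the connected affine group of the line.

Fix $\omega\in\Omega$. By (7) and Lemma 5.1(1), $f_\omega(xU_\xi)=f_\omega(x)U'_\xi$ for all $x$ and $\xi$. So $f_\omega$ restricts to a bijection $f:N_1\to N_1'$. In the notation of §3, equation (7) reads
$$f_{x,a}=\delta_{\tau(\omega,xa)-a}\circ f_{\omega xa}|_{N_1}.$$
By Proposition 5.3 and (F5)(ii), the automorphisms $\delta_{\tau(\omega,xa)-a}$ of $N_1'$ and their inverses are uniformly bounded. By compactness of $\Omega$, the map $f$ is controlled.

Theorem 3.1 now gives an $A$-equivariant isomorphism $N_1\to N_1'$. By (13), $G\cong G'$. ∎

## 6. The corollaries

*Proof of Corollary B.* Parts 1 and 2 follow from Theorem A, since an isomorphism is bi-Lipschitz for any left-invariant Riemannian metrics.

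Part 3 follows from part 1 and the reduction in [Co2], which we recall. Commable groups are quasi-isometric. Focal groups fall into three types, each invariant under quasi-isometry.

- All focal groups of totally disconnected type are commable.
- A focal group of connected type is commable to a purely real Heintze group.
- A focal group of mixed type is commable to a model $H[\varpi,q]$ with $H$ a purely real Heintze group. By results of Cornulier and Dymarz, its quasi-isometry class determines $\varpi$, the non-power integer $q$, and the quasi-isometry class of $H$.

In the last two cases, part 1 determines the Heintze group up to isomorphism. ∎

*Proof of Corollary D.* (1) Exchanging the factors and reversing $\mathbb R$ if necessary, assume $\operatorname{tr}D_1>\operatorname{tr}D_2$ and $\operatorname{tr}D_1'>\operatorname{tr}D_2'$. Under this assumption, Ferragut [Fe, §5.2] proves that every quasi-isometry is at bounded distance from a map
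$$(x_1,x_2,t)\mapsto(\Psi_1(x_1),\Psi_2(x_2),\lambda t+t_0),\qquad\lambda>0.$$
After rescaling the height on the target, Theorem C applies.

(2) For the groups in question, the uniform bounded height theorem of [OA] says the following. There is a finite group $\mathcal A\subset GL(A)$ such that every self-quasi-isometry $\Phi$ satisfies
$$\pi\Phi(g)-\pi\Phi(1)=T_\Phi\,\pi(g)+O(1)$$
for some $T_\Phi\in\mathcal A$. The error depends only on the group and the quasi-isometry constants.

Let $F:G\to G'$ be a quasi-isometry between two such groups, with $F(1)=1$ and coarse inverse $\bar F$. The maps $y\mapsto F(g\bar F(y))$, for $g\in G$, are uniform self-quasi-isometries of $G'$. Their linear parts define a homomorphism from $G$ to a finite group. It is trivial because $G$ is divisible. Hence
$$\pi F(gx)=\pi F(g)+\pi F(x)+O(1).$$

The group $G$ is solvable, so this quasimorphism is at bounded distance from a homomorphism. That homomorphism is locally bounded, hence continuous. Thus $\pi F=L\pi+O(1)$ for a linear map $L$. The same argument for $\bar F$ shows that $L$ is invertible. Identify the two height groups by $L$ and apply Theorem C.

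Finally, a unimodular amenable group is never quasi-isometric to a non-unimodular one, because metric amenability is a quasi-isometry invariant [Co2, §19.2]. So parts 1 and 2 cover all pairs of horospherical products. ∎
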